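# ADMISSIBLE GROUPS OVER GLOBAL FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a global function field with constant field $\mathbb F_q$, and let $G$ be a finite group of order prime to $q$. For $q\equiv 7 \pmod 8$ and for even $q$, we prove that $G$ is admissible over $K$ if and only if its Sylow subgroups are. This is the function field analogue of Schacher's conjecture. For $q\equiv 3\pmod 8$ we prove it for all $G$ with no composition factor $M_{11}$. For $q\equiv1\pmod 4$ we prove it for all $G$ with no composition factor $\mathrm{PSL}_2(\ell)$, $\ell\equiv\pm3\pmod 8$.

MR Classification: 12F12, 16K20, 11R58

## Introduction

A finite group $G$ is **admissible** over a field $K$ if some $K$-central division algebra has a maximal subfield that is Galois over $K$ with group $G$. Schacher [Sch68] showed that $\mathbb Q$-admissible groups have metacyclic Sylow subgroups, and the converse is known as Schacher's conjecture. Sonn [So83] proved it for solvable groups; see [Li94] and [Ne13] for other number fields. Beyond that, it is known for some small groups, such as $M_{11}$ [KN18], and for $\mathrm{PSL}_2(\ell)$ with $\ell$ in certain arithmetic progressions [KLN19]. The conjecture also covers the groups $\mathrm{SL}_2(\ell)$, of which only finitely many are known to be Galois groups over $\mathbb Q$ (see [Ka26]).

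Full answers have been obtained over fields that allow patching. Harbater–Hartmann–Krashen [HHK11] treated function fields of curves over complete discretely valued fields with algebraically closed residue field. Neftin–Paran [NP10] treated quotient fields of two dimensional complete local domains with separably closed residue field. In both settings, a group of order prime to the residue characteristic is admissible exactly when its Sylow subgroups are abelian of rank at most 2. See also [RS13] and [Da23].

These fields serve as models for global fields, where patching is unavailable. Over a global field of characteristic $p$, Schacher showed that the Sylow subgroups of an admissible group at primes other than $p$ are metacyclic. Stern [St86] and Tân [Ta11] showed that normal $p$-subgroups are no obstacle. In this work we address the main remaining question, the converse for groups of order prime to $p$.

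Call a finite group of order prime to $q$ **$q$-metacyclic** if it has generators $\sigma,\tau$ such that
$$\sigma\tau\sigma^{-1}=\tau^{q^d}\tag{1}$$
for some $d\ge1$. This is the function field form of Liedahl's condition [Li94].

**Main Theorem.** *Let $K$ be a global function field with constant field $\mathbb F_q$, and let $G$ be a finite group of order prime to $q$. Assume one of the following:*

*(i) $q\equiv7\pmod 8$, or $q$ is even;*

*(ii) $q\equiv3\pmod 8$, and $M_{11}$ is not a composition factor of $G$;*

*(iii) $q\equiv1\pmod4$, and $G$ has no composition factor $\mathrm{PSL}_2(\ell)$ with $\ell\equiv\pm3\pmod8$ a prime.*

*Then the following are equivalent:*

*(a) $G$ is admissible over $K$.*

*(b) Every Sylow subgroup of $G$ is admissible over $K$.*

*(c) Every Sylow subgroup of $G$ is $q$-metacyclic.*

For example, let $r$ be an odd prime or the square of one, with $|\mathrm{SL}_2(r)|$ prime to $q$. Then $\mathrm{SL}_2(r)$ is admissible over $K$ if and only if the 2-part of $r^2-1$ divides $2(q+1)$. No lower bound on $q$ is needed anywhere. The implication (a)$\Rightarrow$(c) holds without (i)–(iii). We do not know whether the converse holds for the groups excluded in (ii) and (iii).

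The proof first uses embedding problems to reduce to groups without normal subgroups of odd order. These have been classified. The infinite nonsolvable families among them come from $\mathrm{PSL}_2(r)$ with $r=\ell$ or $\ell^2$. Each such group must be realized with a full Sylow 2-subgroup inside one decomposition group and, if $r=\ell^2$, with $(\mathbb Z/\ell)^2$ inside another. As in [KLN19], we obtain such decomposition groups by specializing near the branch locus.

The main new ingredient is a rank two local system on an open subset of the affine plane that meets both requirements. It comes from cyclic covers of degree $N$ of an elliptic curve with two branch points. Related curves occur in work on real multiplication [Me91], [El01], and the complex local systems are studied in [GP20]. What matters here is that the parameter space is rational for every $N$. Moreover, the congruence on $q$ imposed by (c) is exactly what allows descent to $\mathbb F_q$, in one case after a twist in the spirit of Shih [Sh74]. The group $A_7$ and its double cover are handled by a deformation due to Mestre [Me90].

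## 1. Embedding problems

Fix $K$, its constant field $k=\mathbb F_q$, and $p=\operatorname{char}K$. All groups to be realized have order prime to $p$. We write $O(G)$ for the largest normal subgroup of odd order in $G$, and $\Phi(G)$ for the Frattini subgroup.

If $v$ is a place of degree $d$, homomorphisms $\mathrm{Gal}(K_v)\to G$ correspond to pairs $(\sigma,\tau)$ satisfying (1). Here $\sigma$ is the image of a Frobenius element and $\tau$ is the image of a generator of tame inertia. So the $q$-metacyclic groups are the Galois groups of order prime to $p$ over the fields $\mathbb F_{q^d}((\pi))$. In particular, they are closed under subgroups and quotients. We say that $G$ **satisfies (L)** if its Sylow subgroups are $q$-metacyclic.

**Definition 1.1.** An epimorphism $\varphi\colon\mathrm{Gal}(K)\to G$ is **full** if for every prime $\ell$ there are two places $v$ for which $\varphi(\mathrm{Gal}(K_v))$ has index prime to $\ell$. It is **regular** if $\varphi(\mathrm{Gal}(K\bar k))=G$, and **good** if it is full and regular. A group is good if it admits a good epimorphism.

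Schacher's criterion ([Sch68], see also [Ta11, Theorem 3.1]) says that $G$ is admissible over $K$ if and only if it admits a full epimorphism. Hence admissible groups satisfy (L).

We use Chebotarev's theorem [FrJ05, §6.4] in two ways. First, fullness is automatic at primes with cyclic Sylow subgroups. Second, if $\varphi$ is regular, then each conjugacy class is the Frobenius class of as many places of degree $d$ as we wish, for every sufficiently large $d$.

**Lemma 1.2.** *Let $S$ be a nonabelian dihedral, quaternion or semidihedral 2-group. Let $\langle x\rangle$ be a cyclic subgroup of index 2, and let $y\in S\smallsetminus\langle x\rangle$. Then $S$ is $q$-metacyclic if and only if $yxy^{-1}=x^q$. In that case $q\equiv3\pmod4$.*

*Proof.* Write $yxy^{-1}=x^u$. Then $u\equiv-1\pmod 4$ and $u^2\equiv1\pmod{|x|}$. A cyclic normal subgroup with cyclic quotient has index 2, so it is $\langle x\rangle$ up to an automorphism of $S$. Thus the condition is that $q^d\equiv u\pmod{|x|}$ for some $d$. Such a $d$ is odd, so $(qu)^d\equiv1$. Since $(\mathbb Z/|x|)^\times$ is a 2-group, this gives $q\equiv u$. ∎

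**Lemma 1.3.** *Let $G=AH$, where $A$ is an abelian normal $\ell$-subgroup and $H$ is a subgroup. Suppose that a Sylow $\ell$-subgroup of $G$ has generators $\sigma,\tau$ satisfying (1), with $\tau\in A$ and $\sigma\in A\cup H$. Then for every good epimorphism $\varphi$ onto $H$ there is a good epimorphism onto $G$ that agrees with $\varphi$ modulo $A$.*

*Proof.* Replacing $(\sigma,d)$ by $(\sigma^j,jd)$ with $j$ prime to $\ell$, we may take $d$ large. View $A$ as a Galois module via $\varphi$, and view $\sigma$ as an element of one of the two factors of $A\rtimes H$. Choose two unramified places of degree $d$ whose Frobenius is the image of $\sigma$ in $H$. At these places the pair $(\sigma,\tau)$ defines a local lift of $\varphi$ to $A\rtimes H$.

For each $a\in A$, choose a further totally split place $v$ with $q^{\deg v}\equiv1\pmod{|A|}$, and take the local lift $(1,a)$ there.

These lifts are classes in $H^1(K_v,A)$, for $v$ in a finite set $\Sigma$. The Cartier dual of $A$ is unramified on $\Sigma$, so the places of $\Sigma$ have cyclic decomposition groups in its splitting field. Hence $H^1(K,A)\to\prod_{v\in\Sigma}H^1(K_v,A)$ is onto [NSW08, §9.2].

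We obtain a global lift of $\varphi$ to $A\rtimes H$. It is regular, because its inertia groups generate a group containing $A$. Its composition with $A\rtimes H\to G$ is full at $\ell$ by construction, and at the other primes because $\varphi$ is full. ∎

We need two facts about an odd prime $\ell$.

**(F1)** A finite group with a nonabelian metacyclic Sylow $\ell$-subgroup has a quotient of order $\ell$ [Hu67, IV.8.6].

**(F2)** In a metacyclic $\ell$-group, the equation $x^\ell=1$ has at most $\ell^2$ solutions, since such a group is regular [Hu67, III.10]. In particular, if the group is a semidirect product of two nontrivial groups, then both are cyclic.

**Lemma 1.4.** *Let $G=P\rtimes H_0$ satisfy (L), where $P$ is a Sylow $\ell$-subgroup. Suppose that $\ell$ is odd, or $P$ is abelian, or $H_0=1$. Then every good epimorphism onto $H_0$ lifts to a good epimorphism onto $G$.*

*Proof.* If $P$ is abelian, apply Lemma 1.3 with $A=P$.

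Otherwise it suffices to find generators $\sigma,\tau$ of $P$ satisfying (1), such that $\langle\tau\rangle$ is normal in $G$ and $\sigma$ centralizes $H_0$. Indeed, we can then lift to $H=\langle\sigma\rangle\times H_0$ by the abelian case, and apply Lemma 1.3 with $A=\langle\tau\rangle$. Such generators exist if $H_0$ centralizes $P$. So assume that $\ell$ is odd and $A=[P,H_0]\ne1$.

By coprime action, $A=[A,H_0]$ and $P=A\,C_P(H_0)$. Applying (F1) to $A\rtimes H_0$ shows that $A$ is abelian, so $C_A(H_0)=1$ and $P=A\rtimes C_P(H_0)$. By (F2), $A=\langle\tau\rangle$ and $C_P(H_0)=\langle\sigma\rangle$ are cyclic. Write $\sigma\tau\sigma^{-1}=\tau^t$, where $t\equiv1\pmod\ell$.

The powers of $q$ that are $\equiv1\pmod\ell$ are dense in $1+\ell^s\mathbb Z_\ell$, for some $s\ge1$. Since $P$ is $q$-metacyclic, $[P,P]$ is generated by an $\ell^s$-th power. As $\ell$ is odd, every $\ell^s$-th power in $P$ lies in $\langle\tau^{\ell^s}\rangle\rtimes\langle\sigma^{\ell^s}\rangle$. Hence $\tau^{t-1}\in\langle\tau^{\ell^s}\rangle$. So $t$ is a power of $q$ modulo $|\tau|$. ∎

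**Lemma 1.5.** *Let $p\neq2$, and let $V=\mathbb F_2^2$ be a Galois module whose splitting field $L/K$ has group $C_3$ or $S_3$. Let $\Sigma$ be a nonempty finite set of places containing those that ramify in $L$. Given $c_v\in H^1(K_v,V)$ for $v\in\Sigma$, there are a place $w$ and a class $c\in H^1(K,V)$ that restricts to each $c_v$ and is unramified outside $\Sigma\cup\{w\}$.*

*Proof.* The module $V$ is its own Cartier dual. Let $K_\Sigma$ be the maximal separable extension unramified outside $\Sigma$, and let $\mathcal H=H^1(K_\Sigma/K,V)$, a finite group. Put $\lambda(\xi)=\sum_{v\in\Sigma}\langle c_v,\xi_v\rangle$ for $\xi\in\mathcal H$. By Poitou–Tate duality [NSW08, §8.6], it suffices to find $w\notin\Sigma$ such that $\lambda$ vanishes on $\{\xi\in\mathcal H:\xi_w=0\}$.

Let $D$ be the endomorphism field of the simple module $V$. Since $H^1(L/K,V)=0$, the group $\mathcal H$ embeds in $\mathrm{Hom}(\mathrm{Gal}(K_\Sigma/L),V)$. The evaluation map
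$$\mathrm{Gal}(K_\Sigma/L)\to\mathrm{Hom}_D(\mathcal H,V)$$
is onto, because a proper submodule of the target is annihilated by a nonzero element of $\mathcal H$.

The kernel of $\lambda$ contains a $D$-subspace of codimension at most 1, which is the kernel of some $h\in\mathrm{Hom}_D(\mathcal H,V)$. Choose $w$ split in $L$, with Frobenius evaluating to $h$. ∎

**Proposition 1.6.** *Let $G$ satisfy (L). Suppose that $O(G)$ is a 3-group, and that $\bar G=G/O(G)$ is $\mathrm{SL}_2(3)$, $S_4$, $\mathrm{GL}_2(3)$ or the binary octahedral group. Suppose that $O_2(\bar G)$ lifts to a normal 2-subgroup $T$ of $G$. Then $G$ is good.*

*Proof.* The group $T$ is $C_2^2$ or $Q_8$. Put $Z=\Phi(T)$, $V=T/Z$ and $H=G/T$. Then $H$ has a normal Sylow 3-subgroup of index at most 2, and acts on $V$ through $C_3$ or $S_3$. By the Frattini argument, the normalizer $\tilde H$ of a Sylow 3-subgroup of $G$ is a central extension of $H$ by $Z$. Hence $G/Z=V\rtimes H$. Let $S,x,y$ be as in Lemma 1.2, with $S$ a Sylow 2-subgroup of $G$ and $y\in T$.

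Lemma 1.4 gives a good epimorphism $\varphi$ onto $H$. If $|H|$ is even, we take it to lift a quadratic character that ramifies at two places $v_1,v_2$ of odd degree. If $|H|$ is odd, let $v_1,v_2$ be totally split places of odd degree. Let $\Sigma$ consist of $v_1$, $v_2$ and the ramified places. We lift $\varphi$ to $G$ locally at each $v\in\Sigma$.

- If $|H|$ is odd and $v=v_i$, use the pair $(y,x)$.
- At any other $v$ with inertia group of odd order, lift to $\tilde H$, choosing the lift of $\tau$ to have odd order.
- If the inertia group has even order, the decomposition group maps onto a subgroup of order 2 in $S_3$. Up to conjugacy, the preimage of this subgroup in $G$ is $O(G)\rtimes S$. This is the fibre product of its image in $H$ and of $S$ over $S/T$. So it suffices to lift a ramified character from $S/T$ to $S$. Since $x\notin T$, the pair $(y^{\deg v}x^\epsilon,x)$ does this for a suitable $\epsilon\in\{0,1\}$.

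At $v_1$ and $v_2$ these lifts have image of odd index.

By Lemma 1.5 there is a lift of $\varphi$ to $G/Z$ that agrees with the local lifts modulo $Z$ and is unramified outside $\Sigma\cup\{w\}$. The obstruction to lifting it to $G$ lies in $\mathrm{Br}(K)$ and vanishes at every place except possibly $w$. By reciprocity it vanishes.

The inertia group at $v_1$ meets the simple module $V$ nontrivially, so the lift to $G/Z$ is good. Since $Z\le\Phi(S)$, every lift to $G$ is good as well. ∎

## 2. A family of projective representations

In this section $\ell$ is an odd prime and $r\in\{\ell,\ell^2\}$. We assume that $r\ge5$ and $p\nmid|\mathrm{PSL}_2(r)|$. Let $N\geq4$ be the largest power of 2 that divides $r-1$ or $r+1$, and put $m=N/2$.

The Sylow 2-subgroups of $\mathrm{PSL}_2(r)$ and $\mathrm{PGL}_2(r)$ are dihedral of orders $N$ and $2N$. If $r=\ell^2$, then $m\ge4$ and $\ell\equiv\pm(1+m)\pmod N$. In that case $\mathrm{PGL}_2^*(r)$ denotes the subgroup of index 2 in $\mathrm{P\Gamma L}_2(r)$ other than $\mathrm{PGL}_2(r)$ and $\mathrm{P\Sigma L}_2(r)$. Its Sylow 2-subgroups are semidihedral of order $2N$, and all its involutions lie in $\mathrm{PSL}_2(r)$.

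Put $\Lambda=\bar{\mathbb F}_\ell$. For every primitive $N$-th root of unity $\zeta\in\Lambda$ we have $\mathbb F_\ell(\zeta+\zeta^{-1})=\mathbb F_r$.

**Construction 2.1.** Consider the cubic
$$E_{a,b}\colon\quad Y^2=X\bigl(aX^2+(1-a-b)X+b\bigr),$$
with origin $O$ at infinity, and the points
$$T=(0,0),\qquad R=(1,1),\qquad Q=mR+T .$$
Let $\Delta=(1-a-b)^2-4ab$. Let $B\subset\mathbb A^2_k$ be the open set where $ab\Delta\ne0$ and $Q\ne O$. It is nonempty, by Lemma 2.3 below. Since $2Q=NR$ and $\mathrm{Pic}(B)=0$, there is a function $f$ on the family over $B$ with divisor
$$2(Q)-2(O)-N\bigl((R)-(O)\bigr).$$

Identify $\mu_N(\bar k)$ with $\mu_N(\Lambda)$. Over $\bar k$, the cover $z^N=f$ then defines a rank one $\Lambda$-local system $\mathcal L$ on $E\smallsetminus\{Q,O\}$. Since $T\neq O$, the function $f$ is not a square on any geometric fibre. So $\mathcal L$ has order exactly $N$ on each fibre. Its local monodromies at $Q$ and $O$ have order $m>1$.

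For odd $j$, the spaces
$$V_j=H^1(E\smallsetminus\{Q,O\},\mathcal L^j)=H^1_c(E\smallsetminus\{Q,O\},\mathcal L^j)$$
have dimension 2. As $\mathcal L$ is tame, they form a local system on $B_{\bar k}$. Let
$$\rho_j\colon\pi_1(B_{\bar k})\to\mathrm{PGL}_2(\Lambda)$$
be its projective monodromy, and put $\rho=\rho_1$. Multiplying $f$ by a unit on $B$ does not change $\rho_j$.

**Lemma 2.2.** *Up to conjugation in $\mathrm{PGL}_2(\Lambda)$:*

*(a) $\rho_{-j}=\rho_j$.*

*(b) The $\ell$-th power map on coefficients takes $\rho_j$ to $\rho_{\ell j}$.*

*(c) The Frobenius of $k$ takes $\rho_j$ to $\rho_{q^{\pm1}j}$.*

*(d) The involution $\iota(a,b)=(b,a)$ preserves $B$ and takes $\rho_j$ to $\rho_{(1+m)j}$.*

*Proof.* Part (a) is Poincaré duality, since a representation of dimension 2 and its dual are projectively equivalent. Part (b) is clear. Part (c) holds because the $\mu_N$-torsor $z^N=f$ is defined over $k$.

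For (d), compose $(X,Y)\mapsto(1/X,Y/X^2)$ with translation by $T$. This is an isomorphism of elliptic curves $E_{b,a}\to E_{a,b}$ that takes $T$ to $T$ and $R$ to $R+T$. As $m$ is even, it takes $Q$ to $Q$. It therefore replaces $f$ by a function $f'$ with divisor $2(Q)-2(O)-N((R+T)-(O))$. The divisor of $f^{1+m}/f'$ is $N$ times
$$\bigl((Q)-(O)\bigr)-(1+m)\bigl((R)-(O)\bigr)+\bigl((R+T)-(O)\bigr).$$
This divisor is principal, since $Q-mR+T=O$. ∎

We compute local monodromy topologically. When a pointed curve has stable reduction, inertia acts on its prime-to-$p$ fundamental group as it does over $\mathbb C$. It acts by the product of the Dehn twists $t_\delta$ along the vanishing cycles, each raised to the thickness of the corresponding node. (This follows from Abhyankar's lemma, since the boundary of the moduli stack is a relative normal crossings divisor over $\mathbb Z$; see [AMO95].) This outer action determines the projective action on $V_j$. We use two standard consequences.

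**(M1)** If $\mathcal L$ is trivial along $\delta$, then $t_\delta$ acts as the transvection $x\mapsto x\pm\langle x,\delta\rangle\delta$. Here $\delta$ is viewed as a cycle with coefficients in $\mathcal L^{j}$ and in its dual.

**(M2)** Suppose that $\delta_1,\delta_2$ cut $E\smallsetminus\{Q,O\}$ into two pairs of pants, and that $\mathcal L^j$ has nontrivial monodromies $\theta_1,\theta_2$ along them. By Mayer–Vietoris, $V_j$ is the sum of two lines, one for each pair of pants. A product $t_{\delta_1}^{k_1}t_{\delta_2}^{k_2}$ that preserves $\mathcal L$ acts on these lines by scalars with ratio $\theta_1^{\pm k_1}$.

**Lemma 2.3.** *Let $a,b\in\bar k[[\pi]]$. When $(a,b)$ is a point of $B$ over $\bar k((\pi))$, let $\gamma$ generate the image of inertia under $\rho_j$.*

*(a) If $(a,b)$ lies in $B$ and $ab$ is a unit, then $\gamma$ is unipotent.*

*(b) If $a$ and $1-a$ are units and $\operatorname{ord}b=1$, then $(a,b)$ lies in $B$ and $\gamma$ has order $N$.*

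*(c) If $\operatorname{ord}a=\operatorname{ord}b=1$ and $m\ge4$, then $(a,b)$ lies in $B$ and $\gamma$ has order $m$.*

*Proof.* In each case $E$ has good or multiplicative reduction. In the multiplicative case, let $C_0,C_1,\dots$ be the cycle of components of the minimal regular model, with $O$ on $C_0$. Let $d_i$ be the degree of the part of the horizontal divisor of $f$ that meets $C_i$, and put $e_i=\operatorname{ord}_{C_{i+1}}f-\operatorname{ord}_{C_i}f$. Intersecting $\operatorname{div}f$ with $C_i$ gives
$$e_i-e_{i-1}=-d_i,\qquad \sum_i e_i=0 .$$
The monodromy of $\mathcal L$ at the node between $C_i$ and $C_{i+1}$ is $\zeta^{e_i}$, for a primitive $N$-th root of unity $\zeta$ independent of $i$.

(a) The points $R$ and $T$ reduce to smooth points of the cubic. So if the reduction is multiplicative, all $d_i$ and $e_i$ vanish. The only other possible vanishing cycle bounds a disc containing $Q$ and $O$, and $\mathcal L$ is trivial along it too. By (M1), $\gamma$ is a product of commuting transvections.

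(b), (c) The branch points of $X\colon E\to\mathbb P^1$ have valuations $\infty$, $\operatorname{ord}b$, $-\operatorname{ord}a$ and $-\infty$. Hence the cycle has length $2(\operatorname{ord}a+\operatorname{ord}b)$. With a suitable orientation, $R$ meets $C_{\operatorname{ord}a}$ and $T$ meets $C_{\operatorname{ord}a+\operatorname{ord}b}$.

In (b), the point $Q$ meets $C_1$, so $Q\neq O$. We have $(d_0,d_1)=(-2,2)$, and hence $(e_0,e_1)=(1,-1)$. Both nodes have thickness 1, and (M2) gives the order $N$.

In (c), the point $Q$ meets $C_2$, because $4\mid m$. We have $(d_0,d_1,d_2,d_3)=(N-2,-N,2,0)$. Hence $e_1=e_0+N$ and $e_2=e_3=e_0+N-2$. So $e_0=1-3N/4$, and all $e_i$ are odd. The stable model of $(E,Q,O)$ has two nodes of thickness 2, and (M2) gives the order $m$. ∎

**Lemma 2.4.** *There is a point $z_0\in\mathbb A^2(\bar k)$ with $ab\ne0$ at which the complement of $B$ has two transversal smooth branches. The image under $\rho$ of the local fundamental group at $z_0$ is a unipotent group of order $r$.*

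*Proof.* Parametrize the conic $\Delta=0$ by $(a,b)=(t^2,(1-t)^2)$, and put $e=(t-1)/t$. The cubic is then $Y^2=X(tX+1-t)^2$. Its smooth locus is $\mathbb G_m$, with
$$T=-1,\qquad R=\lambda:=\frac{1-\sqrt e}{1+\sqrt e}.$$
Let $z_0$ be a point where $\lambda$ is a primitive $N$-th root of unity. There $\lambda$ is a local coordinate on the conic, and $\lambda^m+1$ has a simple zero. So the curve $Q=O$ is smooth at $z_0$ and transversal to the conic.

The local monodromy is generated by $t_\delta$ and $t_{\delta'}$, where $\delta$ is nonseparating and $\delta'$ bounds a disc that contains $Q,O$ and is disjoint from $\delta$. As in Lemma 2.3(a), $\mathcal L$ is trivial along both curves. Let $\eta$ be its monodromy along a loop that meets $\delta$ once and avoids the disc. Since $\mathcal L$ has order $N$ and its monodromy at $Q$ has order $m$, the root of unity $\eta$ has order $N$.

The loop $\delta$ belongs to a free basis of the fundamental group of $E\smallsetminus\{Q,O\}$. So its twisted homology classes are nonzero, and $t_\delta$ is a nontrivial transvection.

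Removing the disc and cutting along $\delta$ leaves a pair of pants on which $\mathcal L$ is trivial. Its boundary gives the relation $\delta'=\pm(1-\eta^{\pm1})\delta$, with opposite exponents for $\mathcal L$ and its dual. By (M1),
$$t_{\delta'}-1=(2-\eta-\eta^{-1})(t_\delta-1).$$
Finally, $1$ and $2-\eta-\eta^{-1}$ generate the additive group of $\mathbb F_r$. ∎

We now descend $\rho$ to $k$. Put $s=a+b$ and $n=ab$. We distinguish two cases. In both of them $q\equiv3\pmod4$.

**Case I:** $q\equiv-1\pmod N$. Put $F=k(a,b)$.

**Case II:** $m\ge4$ and $q\equiv m-1\pmod N$. Put $F=k(x_1,x_2)$, where $a=x_1+\sqrt{-1}\,x_2$ and $b=x_1-\sqrt{-1}\,x_2$. Thus $F=k(s,n,\sqrt{4n-s^2})$.

In either case $F$ is the function field of a $k$-form of the plane, and $F\bar k=\bar k(a,b)$.

**Proposition 2.5.** *In Cases I and II the following hold.*

*(a) After conjugation, the image of $\rho$ is $\mathrm{PGL}_2(r)$.*

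*(b) $\rho$ extends to $\psi\colon\mathrm{Gal}(F)\to\mathrm{PGL}_2(r)$. The subgroup $\mathrm{PSL}_2(r)$ corresponds to $F(\sqrt{c\,ab})$, for some $c\in k^\times$.*

*(c) In Case II with $r=\ell^2$, $\psi$ extends to $\mathrm{Gal}(k(s,n))\to\mathrm{P\Gamma L}_2(r)$. The subgroups $\mathrm{PGL}_2(r)$ and $\mathrm{PGL}_2^*(r)$ correspond to $F$ and to $k\bigl(s,n,\sqrt{c'n(4n-s^2)}\bigr)$, for some $c'\in k^\times$.*

*Proof.* By Lemma 2.2, conjugation by $\mathrm{Gal}(F)$ preserves the equivalence class of $\rho$. In Case II this holds because the Frobenius is combined with $\iota$, and $q(1+m)\equiv-1\pmod N$.

(a) Suppose that the image $H$ of $\rho$ fixes a line. By Lemma 2.4 this line is unique. The ratio $\omega$ of the characters on the line and on the quotient is therefore invariant under conjugation by $\mathrm{Gal}(F)$.

Consider the $k((\pi))$-point $(a,b)=(-1,\pi)$ in Case I, and $(x_1,x_2)=(0,\pi)$ in Case II. By Lemma 2.3, $\omega$ takes a generator of inertia at this point to an element of order divisible by 4. Invariance under Frobenius forces this order to divide $q-1$, a contradiction.

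So $H$ is irreducible. It contains a unipotent group of order $r$ and an element of order $N\geq 4$. By Dickson's classification [Hu67, II.8.27], $H$ is conjugate to $\mathrm{PSL}_2(r')$ or $\mathrm{PGL}_2(r')$, for a power $r'\ge r$ of $\ell$. Since $r\equiv\pm1\pmod N$, Lemma 2.2(a),(b) shows that $\mathrm{tr}^2/\det$ takes values in $\mathbb F_r$ on $H$. Hence $r'=r$. Finally, $\mathrm{PSL}_2(r)$ has no element of order $N$.

(b) The group $\mathrm{Gal}(F)$ normalizes $\ker\rho$, so it acts on $H$. This action preserves $\mathrm{tr}^2/\det$, hence it is inner. Since $H$ has trivial center, this defines $\psi$.

By Lemma 2.3(a),(b) and Lemma 2.2(d), the quadratic character defined by $\mathrm{PSL}_2(r)$ ramifies on the affine plane exactly along $a=0$ and $b=0$. So it is the character of $\sqrt{c\,ab}$.

(c) Elements of $\mathrm{Gal}(k(s,n))$ outside $\mathrm{Gal}(F)$ take $\rho$ to $\rho_{1+m}$, which is equivalent to $\rho_\ell$. By Lemma 2.2(b), they normalize $\ker\rho$ and act on $H$ as semilinear automorphisms. This gives the extension.

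The quadratic character with kernel $\mathrm{P\Sigma L}_2(r)$ becomes that of $\sqrt n$ over $\bar k(a,b)$. So it is given by $\sqrt{c'n}$ or by $\sqrt{c'n(4n-s^2)}$. In the second case, a generator of inertia along $s^2=4n$ would lie in $\mathrm{PGL}_2^*(r)\smallsetminus\mathrm{PSL}_2(r)$, and so would have order divisible by 4. But its square generates the inertia along $a=b$, which has odd order by Lemma 2.3(a). So the first case holds. The character with kernel $\mathrm{PGL}_2^*(r)$ is the product of those with kernels $\mathrm{P\Sigma L}_2(r)$ and $\mathrm{PGL}_2(r)$. ∎

## 3. Specialization and admissibility

We first realize the nonsolvable groups that we need, and then prove the main theorem (Theorem 3.6).

**Lemma 3.1.** *Let $U$ be a smooth $K$-rational variety and let $\psi\colon\pi_1(U)\to G$ be an epimorphism. Let $z_v\in U(K_v)$ be given at finitely many places $v$. Then there is $z\in U(K)$ such that $z^*\psi$ is onto, and its restriction to each $\mathrm{Gal}(K_v)$ is conjugate to $z_v^*\psi$.*

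*Proof.* The conjugacy class of $z_v^*\psi$ is locally constant in $z_v$. So we may move the $z_v$ into any dense open subset, and assume that $U$ is open in an affine space. The field $K$ is Hilbertian, and its Hilbert sets are dense for any finite set of valuations [FrJ05, §19.8]. ∎

**Proposition 3.2.** *Suppose that $q\equiv3\pmod4$, and let $r\geq5$ be an odd prime or the square of one. Let $G$ be $\mathrm{PSL}_2(r)$, $\mathrm{SL}_2(r)$, $\mathrm{PGL}_2(r)$, $\mathrm{PGL}_2^*(r)$, or a double cover of $\mathrm{PGL}_2(r)$ with quaternion or semidihedral Sylow 2-subgroups. If $G$ satisfies (L), then $G$ is good.*

*Proof.* Since $3$ divides $|G|$, we have $q\geq7$. By Lemma 1.2, $\mathrm{PGL}^*_2(r)$ falls under Case II, $\mathrm{PSL}_2(r)$ under Case I or II, and the other groups under Case I.

In Parts A–C we construct a smooth $k$-rational variety $U$, a homomorphism $\pi_1(U)\to G$ that is onto on $\pi_1(U_{\bar k})$, and a point of $U(k((\pi)))$ with the following property.

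$(*)$ The image of $\mathrm{Gal}(k((\pi)))$ has odd index in $G$, and the image of inertia generates $G/[G,G]$.

*Part A: Case I, trivial center.* Choose $a_0\in k^\times$, $a_0\neq1$, such that $ca_0$ is a square. At the point $(a_0,\pi)$ the inertia group has order $N$, and Frobenius inverts it. So $(*)$ holds for $G=\mathrm{PGL}_2(r)$ and $U=B$.

For $G=\mathrm{PSL}_2(r)$, let $U$ be the preimage of $B$ under
$$(u_1,u_2)\mapsto(a,b)=(u_1^2/c,\,u_2^2).\tag{2}$$
This is an abelian cover on which $c\,ab$ is a square. So the monodromy group on $U$, geometric as well as arithmetic, is $\mathrm{PSL}_2(r)$. The point $(a_0,\pi)$ lifts to $U$ over $k((\sqrt\pi))$, where the Galois image has order divisible by $N$. This gives $(*)$.

*Part B: Double covers.* Let $G$ be a double cover of $\mathrm{PGL}_2(r)$, and let $\beta\in\mathrm{Br}(k(a,b))[2]$ be the obstruction to lifting $\psi$ to $G$. By Lemma 2.3(a), $\beta$ is unramified along every curve in $\mathbb A^2$ other than $a=0$ and $b=0$.

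Consider one of these two lines. Its tame decomposition group is $I\rtimes\Gamma$, where $\Gamma$ is the Galois group of the residue field. The group $\psi(I)=\langle\gamma\rangle$ has order $N$. A lift $x\in G$ of $\gamma$ generates a cyclic subgroup of index 2 in a Sylow 2-subgroup.

The normalizer of $\langle\gamma\rangle$ in $\mathrm{PGL}_2(r)$ is dihedral, and the centralizer is its cyclic subgroup of index 2. Lifts of elements of the centralizer commute with $x$. Lifts of the other elements of the normalizer take $x$ to $x^q$, by Lemma 1.2.

An element $g\in\Gamma$ acts on $I$ by $q^{\deg g}$, where $\deg g$ is its image in $\mathrm{Gal}(k)=\hat{\mathbb Z}$. So $\psi(g)$ centralizes $\gamma$ exactly when $\deg g$ is even. Hence every lift of $\psi(g)$ takes $x$ to $x^{q^{\deg g}}$. In other words, the lift $I\to\langle x\rangle$ is equivariant. The local obstruction is therefore inflated from $\Gamma$, and has trivial residue.

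Thus $\beta\in\mathrm{Br}(\mathbb A^2_k)[2]=0$, and $\psi$ lifts to $G$ on a dense open subset of $B$.

For $G=\mathrm{SL}_2(r)$, let $\beta$ be the obstruction for the preimage of $\mathrm{PGL}_2(r)$ in $\mathrm{SL}_2(\Lambda)$. It is ramified at most along $a=0$ and $b=0$. The map (2) has ramification index 2 along both lines. So the pullback of $\beta$ is unramified on the $(u_1,u_2)$-plane, and hence zero. This pullback is the obstruction to lifting from $\mathrm{PSL}_2(r)$ to $G$.

In both situations the center of $G$ lies in the commutator subgroup of a Sylow 2-subgroup, and hence in its Frattini subgroup. So surjectivity and $(*)$ pass to the lift, after moving the local point slightly if necessary.

*Part C: Case II.* For $G=\mathrm{PSL}_2(r)$, let $U$ be a suitable open subset of the cone $w^2=c(x_1^2+x_2^2)$. The corresponding conic has a $k$-point $(w^0:x_1^0:x_2^0)$, so the cone is $k$-rational. At the point $\pi\cdot(w^0,x_1^0,x_2^0)$ we have $\operatorname{ord}a=\operatorname{ord}b=1$. So the inertia group has order $m\ge4$, and Frobenius inverts it. This gives $(*)$.

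For $G=\mathrm{PGL}_2^*(r)$, let $U$ be a suitable open subset of the surface $w^2=c'n(4n-s^2)$. Putting $z=w/n$ gives $n=c's^2/(4c'-z^2)$, so the surface is $k$-rational.

Consider the point $(s,n)=(0,\pi)$, and let $(\sigma,\gamma)$ be the corresponding pair in $\mathrm{P\Gamma L}_2(r)$. By Proposition 2.5(c), $\gamma\in G\smallsetminus\mathrm{PSL}_2(r)$. By Lemma 2.3(c), applied over $k((\sqrt{-\pi}))$, the element $\gamma^2$ has order $m$. So $\gamma$ has order $N$. We claim that $\sigma\in G$.

By Lemma 1.2, $\gamma$ and $\gamma^q=\sigma\gamma\sigma^{-1}$ are conjugate in $G$. So it suffices to show that $G$ contains the centralizer of $\gamma$ in $\mathrm{P\Gamma L}_2(r)$. The element $\gamma^2$ lies in a unique split torus $C\cong\mathbb F_r^\times$. The normalizer of $C$ acts on the subgroup of order $N$ in $C$ through $\{\pm1,\pm(1+m)\}$, and the kernel of this action is $C$. Hence the centralizer of $\gamma^2$ is $C\langle\gamma\rangle$, and $\gamma$ acts on that subgroup by $1+m$. The elements of $C$ that commute with $\gamma$ are therefore squares in $C$, and lie in $\mathrm{PSL}_2(r)$. The claim follows.

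So the point lifts to $U$. As $\sigma$ acts on $\langle\gamma\rangle$ by an automorphism of order 2, the order of $\langle\sigma,\gamma\rangle$ is divisible by $2N$. This gives $(*)$.

*Part D: Specialization.* Property $(*)$ persists under constant extensions of odd degree. So it holds for a point of $U(K_v)$, at every place $v$ of odd degree. The Sylow subgroups of $G$ of odd order are cyclic, except for the prime $\ell$ when $r=\ell^2$.

In that case, let $t_1,t_2$ be local equations of the two branches at the point $z_0$ of Lemma 2.4. By Abhyankar's lemma there is a finite field $k_0\supseteq k(\mu_\ell,\sqrt{-1})$ such that, over the completed local ring $k_0[[t_1,t_2]]$, the cover defined by $\psi$ is a union of copies of the Kummer cover given by $t_1^{1/\ell},t_2^{1/\ell}$.

Let $v$ be a place whose residue field contains $k_0$, and let $\theta$ be an element of that residue field which is not an $\ell$-th power. The $K_v$-point $(t_1,t_2)=(\pi,\theta\pi)$ has Galois image $(\mathbb Z/\ell)^2$. After enlarging $k_0$, each $U$ above is dominated by the plane with coordinates $\sqrt a,\sqrt b$, which splits completely over $z_0$. So this point, moved slightly if necessary, gives a point of $U(K_v)$ whose image has index prime to $\ell$.

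Apply Lemma 3.1 to $U_K$, with two places of each kind that is needed. We obtain a full epimorphism onto $G$. The image of $\mathrm{Gal}(K\bar k)$ contains $[G,G]$ and all inertia groups. By $(*)$ it is $G$. ∎

**Proposition 3.3.** *Let $G$ be $A_7$ or its nontrivial double cover, and let $H$ be the preimage in $G$ of $A_7\cap(S_4\times S_3)$. If $H$ is good, then so is $G$.*

*Proof.* We follow Mestre [Me90]. Note that $p>7$. A good epimorphism $\varphi$ onto $H$ defines an étale $K$-algebra of degree 7. Let $g=\prod_{i=1}^7(x-x_i)$ be the characteristic polynomial of a generator of this algebra.

Consider the alternating matrix with off-diagonal entries $1/(x_i-x_j)$. Its principal Pfaffians of size 6 are nonzero rational functions of the $x_i$, as one sees by induction from the residue along $x_i=x_j$. So for a general generator, its kernel is spanned by one vector $(l_i)$, and all $l_i$ are nonzero. By Hilbert 90 we may assume that the Galois group permutes the $l_i$ as it permutes the $x_i$. Then $h=g\sum_i l_i^2/(x-x_i)$ lies in $K[x]$ and is prime to $g$, and
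$$(h/g)'=-\Bigl(\sum_i\frac{l_i}{x-x_i}\Bigr)^2 .$$

So for the tame map $t=g/h$ of degree 7, the divisor of $dt$ is even. Hence all ramification indices are odd. Let $\psi\colon\mathrm{Gal}(K(t))\to S_7$ be the monodromy. Its inertia groups have odd order, and its specialization at $t=0$ is the image of $\varphi$ in $A_7$.

The sign of $\psi$ is unramified on $\mathbb P^1_K$, hence constant, hence trivial. The image of $\psi$ is transitive and contains a 3-cycle, so it is $A_7$. Likewise, the obstruction to lifting $\psi$ to $G$ is unramified, hence constant, and it vanishes at $t=0$. So $\psi$ lifts to an epimorphism onto $G$.

The index of $H$ is 35, and the Sylow 5- and 7-subgroups are cyclic. Apply Lemma 3.1 with points close to $t=0$, at the places where $\varphi$ is full for the primes 2 and 3. The center of $G$ lies in the Frattini subgroup of a Sylow 2-subgroup, so the resulting epimorphism is full. It is regular because $G$ is perfect. ∎

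We recall the structure of groups with metacyclic Sylow subgroups; cf. [CS81].

**Proposition 3.4.** *Suppose that all Sylow subgroups of $G$ are metacyclic and $O(G)=1$. Then $G$ is one of the following:*

*(1) a 2-group, or $(\mathbb Z/2^n)^2\rtimes C_3$ with faithful action;*

*(2) $\mathrm{SL}_2(3)$, $S_4$, $\mathrm{GL}_2(3)$ or the binary octahedral group;*

*(3) one of the groups listed in Proposition 3.2;*

*(4) $A_7$, its nontrivial double cover, or $M_{11}$.*

*Proof.* A group with a metacyclic Sylow 2-subgroup has a normal 2-complement, unless that subgroup is homocyclic, dihedral, quaternion or semidihedral (see [CG12]). These four cases are classified in [Br64], [GW65], [BS59] and [ABG70]. The hypothesis at odd primes rules out the composition factors $\mathrm{PSL}_3$, $\mathrm{PSU}_3$, and $\mathrm{PSL}_2(\ell^n)$ with $n\ge3$. The listed groups remain. ∎

**Lemma 3.5.** *Suppose that all Sylow subgroups of $G$ are metacyclic and $O(G)\ne1$. Let $\ell$ be the largest prime dividing $|O(G)|$, and let $M$ be a Sylow $\ell$-subgroup of $O(G)$. Put $\bar G=G/O(G)$. Then $M$ is normal in $G$. If $\ell$ divides $|\bar G|$, then one of the following holds.*

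*(a) $\bar G$ is solvable, $O(G)=M$ is a 3-group, and $O_2(\bar G)$ lifts to a normal 2-subgroup of $G$.*

*(b) $\bar G$ is not solvable, $G=M\rtimes H$, and a Sylow $\ell$-subgroup of $G$ is the direct product of $M$ and a subgroup of $H$, both cyclic.*

*Proof.* A group of odd order with metacyclic Sylow subgroups has a Sylow tower [Go80, Theorem 7.6.1]. So $M$ is normal. Assume that $\ell$ divides $|\bar G|$, and put $W=M/\Phi(M)$, of dimension at most 2.

We first show that if $\dim W=2$, then no involution $z\in G$ with central image in $\bar G$ acts on $W$ as $-1$. For this we may divide by $\Phi(M)$. By the Frattini argument $G=O(G)C_G(z)$, so $C_G(z)$ contains an element of order $\ell$. If $z$ acts as $-1$, this element lies outside $W$, contradicting (F2).

Suppose that $\bar G$ is solvable. By Proposition 3.4, $\ell=3$, so $O(G)=M$ and $\bar G$ acts on $W$. Moreover, $O_2(\bar G)$ is abelian or $Q_8$, and it equals its commutator with an element of order 3. If its image in $\mathrm{GL}(W)\le\mathrm{GL}_2(3)$ is nontrivial, that image is $Q_8$. Then the central involution of $\bar G$ acts as $-1$, which is impossible. So a Sylow 2-subgroup $T$ of the preimage of $O_2(\bar G)$ centralizes $W$, and hence $M$. This preimage is $M\times T$, which gives (a).

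Suppose that $\bar G$ is not solvable, and let $G_0$ be the last term of the derived series of $G$. By Proposition 3.4, its image in $\bar G$ is quasisimple, of index at most 2, with center of order at most 2. If $G_0$ acts nontrivially on $W$, its image in $\mathrm{GL}(W)$ is a perfect subgroup of $\mathrm{SL}_2(\ell)$, hence $\mathrm{SL}_2(\ell)$ or $\mathrm{SL}_2(5)$. This image is then a quotient of $G_0/O(G_0)$, and again a central involution of $\bar G$ acts as $-1$. So $G_0$ acts on $M$ through an $\ell$-group, and hence trivially.

By (F1), a Sylow $\ell$-subgroup $P_0$ of $G_0$ is abelian. By transfer [Hu67, IV.2.2], $P_0\cap Z(G_0)=1$, so $G_0\cap M=1$. Thus $M\times P_0$ is a Sylow $\ell$-subgroup of $G$. Both factors are cyclic by (F2). By Gaschütz's theorem [Hu67, I.17.4], $M$ has a complement in $G$. This gives (b). ∎

We can now prove the main theorem.

**Theorem 3.6.** *Assume one of the hypotheses (i)–(iii) of the Main Theorem. If $G$ satisfies (L), then $G$ is good. Consequently, conditions (a), (b) and (c) of the Main Theorem are equivalent.*

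*Proof.* We argue by induction on $|G|$. Condition (L) passes to subgroups and quotients. Each smaller group used below is solvable or has the same nonabelian composition factors as $G$.

Suppose first that $O(G)=1$, and use Proposition 3.4. The groups in (1) are good by Lemma 1.4, and those in (2) by Proposition 1.6.

If $q\equiv1\pmod4$, Lemma 1.2 shows that the only groups in (3) and (4) that satisfy (L) are the $\mathrm{PSL}_2(\ell)$ with $\ell\equiv\pm3\pmod8$. These are excluded by (iii). The Sylow 2-subgroups of $M_{11}$ are semidihedral of order 16. So $M_{11}$ satisfies (L) only if $q\equiv3\pmod8$, and then it is excluded by (ii). The remaining groups are good by Propositions 3.2 and 3.3.

Now suppose that $O(G)\ne1$, and let $\ell$ and $M$ be as in Lemma 3.5. If $\ell\nmid|\bar G|$, then $M$ is a normal Sylow subgroup, and Lemma 1.4 applies. In case (a) of Lemma 3.5, either $G$ has a nontrivial abelian normal Sylow 2-subgroup and Lemma 1.4 applies, or $G$ is as in Proposition 1.6. In case (b), apply Lemma 1.3 with $A=M$ and with $d$ such that $q^d\equiv1\pmod{|M|}$. This completes the induction.

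By Schacher's criterion, good groups are admissible and admissible groups satisfy (L). So (a) and (c) are equivalent. Applying this to the Sylow subgroups of $G$ shows that (b) and (c) are equivalent. ∎

**Remark 3.7.** By [St86] (see [Ta11, Theorem 1.1]), a group with a normal Sylow $p$-subgroup $P$ is admissible over $K$ whenever its quotient by $P$ is. So if that quotient satisfies one of (i)–(iii), the group is admissible exactly when its Sylow subgroups at the primes other than $p$ are $q$-metacyclic.
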